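\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\st}[1]{\langle #1\rangle}

\begin{document}
\title{Counting rational curves of higher degree via degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which rational curves in a union of five hyperplanes of $\PP^4$
lift to a nearby generic quintic threefold, and in how many ways.
For lines the answer is due to Katz and Nishinou.
We give the complete answer for conics, and a lifting criterion for smooth
rational curves of degree at most $7$.
In every large degree $d$, each hyperplane contains at least $420^d$ curves
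which lift uniquely, and there is a single cycle of lines with at least
$549^d$ rigid lifts.
For Calabi-Yau hypersurfaces of any dimension, we determine the base of the
exponential growth of the corresponding count up to a factor of $13$.
\end{abstract}
\maketitle

\section{Introduction}
Let a quintic threefold degenerate generically to the union of the coordinate
hyperplanes of $\PP^4$.
Following an idea of Katz \cite{K1,K2}, Nishinou \cite[Section 3]{N} determined
the limits of its lines.
Consider the lines in one hyperplane which meet the other hyperplanes only at
singular points of the total space.
Exactly $575$ of them avoid the coordinate lines (class (1)), and each of these
has one lift. The others (class (2)) have none.

Here we treat curves of higher degree in the same degeneration.
Section \ref{sec:def} shows that the same lifting criterion holds for smooth
rational curves of degree at most $7$.
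Section \ref{sec:conics} finds all limits of conics with their multiplicities
(Theorem \ref{thm:conics}). The result is the decomposition
\[
609250=5\cdot 67200+10\cdot 24625+375\cdot 72,
\]
whose last term comes from curves of class (2).
Section \ref{sec:large} deals with every large degree $d$
(Theorem \ref{thm:large}).
Each hyperplane contains at least $420^d$ curves of class (1) with a unique lift,
while one cycle of class (2) has at least $549^d$ lifts.
In particular, the number $r_d$ of rigid rational curves of degree $d$ on a
generic quintic satisfies
\[
549^d\le r_d\le 5\cdot 3125^d .
\]
Section \ref{sec:higher} gives the bounds $(n^n/13)^d$ and $n\cdot(n^n)^d$ for
Calabi-Yau hypersurfaces of degree $n$. Their logarithms agree asymptotically
as $n$ grows.

Limits of lines were also studied in \cite{W,MR}, and Katz \cite{K4} describes
the distribution of conics for degenerations with two components.
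Clemens \cite{C} and Katz \cite{K3} proved that $r_d>0$, and Ran \cite{R} has
existence results in higher dimension.
Finiteness of the set of smooth rational curves is proved for $d\le 12$ in
\cite{K3,JK,Co,BF}.
The virtual numbers of mirror symmetry grow roughly like $1980^d$
\cite{CDGP,CSV}. By themselves they give no lower bound for $r_d$, since
families and multiplicities may contribute to them.
Our bound concerns actual curves and reaches $83$ percent of the predicted
exponent.
We do not obtain the full exponent, or exact numbers for $d\ge3$.
The curves of Section \ref{sec:large} are immersed, and we do not prove that
they are embedded.

The construction in large degree rests on two ideas:
\begin{itemize}
\item A cyclic cover of degree $w$ of a coordinate line has about $3^{5w}$
local lifts, and more after suitable lines are attached to it.
\item Along a chain of such covers the lifting equations are triangular, except
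for the last one, which can be analysed explicitly.
\end{itemize}
Passing from leading terms to actual curves is the method of tropical
correspondence theorems \cite{M,NS}.
Our chains are modelled on the broken lines of Gross \cite{G} in the affine
manifolds of \cite{GS}. No result from these theories is needed.

\section{Rational curves in quintic hypersurfaces via deformation}\label{sec:def}
\subsection{The central fiber}
We work over $\CC$. Let $f$ be a quintic form and put
\[
X_t=\{x_0x_1x_2x_3x_4+tf=0\}\subset\PP^4,\qquad H_i=\{x_i=0\}.
\]
The word generic refers to a dense Zariski open set, which may depend on the
degree of the curves.
We write $\st j$, $\st{lm}$, $\st{jlm}$ for the coordinate subspaces on which
all the other coordinates vanish, and call them \emph{vertices}, \emph{edges}
and \emph{faces}.
A \emph{special point} is a zero of $f$ on an edge.
A \emph{chord} is a line through a special point of $\st{jl}$ and a special point
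of $\st{jm}$. Its \emph{foot} is its intersection with $\st{lm}$.
A \emph{spoke} is a line through a special point of $\st{lm}$ and a vertex
$\st j$, $j\ne l,m$.

\begin{defn}
The form $f$ is \emph{good} if it satisfies the following conditions.
\begin{itemize}
\item[(G1)] It is nonzero at the vertices, and on each edge the $5$ special
points and the $75$ feet are $80$ distinct points.
\item[(G2)] It has five distinct zeros on every chord and on every spoke.
\end{itemize}
\end{defn}

If every $x_i^5$ has coefficient $1$, then $f|_{\st{lm}}=\prod_r(x_l+rx_m)$ for
$l<m$, where the product of the five numbers $r$ is $1$.
The possible ordered collections of these numbers form a torus $\TT$ of
dimension $40$.

\begin{lem}\label{lem:good}
Every point of some dense open set $\TT^\circ\subset\TT$ comes from a good form.
In particular, a generic $f$ is good.
\end{lem}
\begin{proof}
Up to sign, the values of $x_m/x_l$ at the $80$ points are distinct characters of
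$\TT$. So (G1) holds on a dense open set.
Now add terms $x_jx_lx_mQ$ with $Q$ quadratic, which vanish on all edges.
On a chord, the cubic $f/x_lx_m$ is nonzero at the foot and changes by an
arbitrary multiple of $x_j$.
On a spoke, with affine coordinate $x_j$, the quartic $f/x_j$ changes by an
arbitrary polynomial of degree at most $2$. So a general choice gives (G2).
\end{proof}

\subsection{A sufficient condition for liftability}
A \emph{lift} of a curve or cycle in $X_0$ is an analytic family of irreducible
rational curves in $X_t$, possibly after base change, converging to it as a cycle.
We count lifts by the number of curves they give in one nearby fiber.
A rational curve in the smooth locus of a quintic $X$ is \emph{rigid} if its
normalization $\varphi$ is an immersion with normal bundle $\OO(-1)^{\oplus2}$.

\begin{lem}\label{lem:rigid}
Let $X=\{F=0\}$, and let $p=(p_0,\dots,p_4)$ be binary forms of degree $d\ge1$
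without common zero, with $F(p)=0$. Then $p$ is the normalization of a rigid curve
if and only if the differential of $p\mapsto F(p)\in H^0(\OO(5d))$ is surjective.
The number of rigid curves of degree $d$ in $X$ is at most its generic value
$r_d$, and $r_d\le5^{5d+1}$.
\end{lem}
\begin{proof}
Surjectivity implies that the partial derivatives of $F$ have no common zero on
the curve. In that case the Euler sequence identifies the cokernel with
$H^1(\varphi^*T_X)$.
The bundle $\varphi^*T_X$ has degree $0$ and receives a nonzero map from $\OO(2)$.
So this group vanishes exactly when the bundle is $\OO(2)\oplus\OO(-1)^{\oplus2}$.
Then $\varphi$ is an immersion, hence not a multiple cover.
Rigid curves persist under small changes of $F$ by the implicit function theorem.
Each gives a separate irreducible component of an intersection of $5d+1$ quintics
in $\PP^{5d+4}$, so the bound follows from B\'ezout's inequality
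\cite[Section 12.3]{F}.
\end{proof}

Let $I$ be $\{1,2,3,4\}$ or $\{0,1,2,3,4\}$. Consider binary forms
$(p_i)_{i\in I}$ of degree $d$ whose product has distinct zeros, and put $p_0=0$
if $0\notin I$. Our basic system of $|I|d$ equations is
\begin{equation}\label{eq:star}
f(p(a))=0\quad\text{for every zero $a$ of }\prod_{i\in I}p_i .\tag{$*$}
\end{equation}
A solution is \emph{regular} if the differentials of these equations are
independent. Regular solutions persist under small changes of $f$.

\begin{defn}
A rational curve in $H_0$ is of \emph{class} (1) if its normalization solves
\eqref{eq:star} with $I=\{1,2,3,4\}$, and similarly for the other $H_i$.
Such a curve avoids the edges. A curve which meets an edge is of \emph{class} (2).
\end{defn}

\begin{lem}\label{lem:lift}
Let $p$ be a regular solution of \eqref{eq:star}.
\begin{enumerate}
\item If $0\notin I$, then $p$ is the normalization of a curve of class $(1)$.
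This curve has exactly one lift, and the lift is rigid.
\item If $0\in I$, write $f(p)=-c\prod p_i$. If $c\ne0$, and $dc\neq0$ on the
manifold of solutions, then $p$ is the normalization of a rigid curve in $X_{1/c}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Pi=\prod_{i\in I}p_i$. The system \eqref{eq:star} says that
$q\Pi+f(p)=0$ for a form $q$ of degree $(5-|I|)d$.
Varying $q$ gives all multiples of $\Pi$, and the quotient of $H^0(\OO(5d))$ by
these is given by evaluation at the zeros of $\Pi$.
So regularity means that $(q,p)\mapsto q\Pi+f(p)$ has surjective differential.
In case (2), $q=c$, and $dc\ne0$ means that surjectivity holds with $c$ fixed.
Lemma \ref{lem:rigid} applies.

In case (1) the solutions form a manifold of dimension $4$, which is locally a
$GL_2$-orbit. So $p$ is not a multiple cover.
After the substitution $p_0=tq$, the equation of $X_t$ becomes
$q\Pi+f(tq,p_1,\dots,p_4)=0$.
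Its solutions are smooth of relative dimension $4$ over the $t$-line, which gives
one rigid lift.
Any lift can be parametrized so as to converge to $p$.
Then $p_0/t=-f(p)/\Pi$ converges to $q$, so it is the lift just found.
\end{proof}

\subsection{A necessary condition for liftability}
For a smooth rational curve or a possibly singular conic $C\subset X_0$, let $S$ be
the set of $i$ such that $H_i$ contains a component of $C_{\rm red}$.
Put $g=\prod_{i\notin S}x_i$ and $Z_C=C\cap\{g=0\}$.

\begin{lem}\label{lem:nec}
If $C$ is a flat limit of curves in $X_t$, then $f$ vanishes on the scheme $Z_C$.
\end{lem}
\begin{proof}
Since $g$ is not a zero divisor on $C$, it cuts out a subscheme of the family
which is flat over the base. On this subscheme $tf=0$, hence $f=0$.
\end{proof}

\begin{lem}\label{lem:dim}
Let a smooth irreducible variety $V$ parametrize a flat family of subschemes
$Z_v\subset\PP^4$ of length $\mu$, each imposing independent conditions on
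quintics. For generic $f$, the scheme $\{v:f|_{Z_v}=0\}$ is empty if $\dim V<\mu$.
If $\dim V=\mu$, it is finite and reduced, and the pairs $(v,f)$ avoid any
prescribed proper closed subset of the incidence variety.
\end{lem}
\begin{proof}
The incidence variety is a vector bundle over $V$, of total dimension
$126+\dim V-\mu$. Apply generic smoothness to its projection to the
$126$-dimensional space of quintics.
\end{proof}

\begin{thm}\label{thm:seven}
Let $f$ be generic and $d\le7$. A smooth rational curve of degree $d$ in $X_0$
lifts if and only if it is of class $(1)$. There are finitely many such curves,
and each has exactly one lift.
\end{thm}
\begin{proof}
On an integral nondegenerate curve of degree $d$ in $\PP^r$, forms of degree at
least $d+1-r$ cut out complete linear systems \cite{GLP}.
Hence $Z_C$ imposes $(5-|S|)d$ independent conditions on quintics.
The curves with a given $S$ form a smooth irreducible variety of dimension
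$(5-|S|)(d+1)-4$.
By Lemmas \ref{lem:nec} and \ref{lem:dim}, a liftable curve has $|S|=1$ and $Z_C$
reduced, so it is of class (1).
Lemma \ref{lem:dim} also shows that the smooth curves of class (1) are finite in
number and regular. Now use Lemma \ref{lem:lift}.
\end{proof}

\section{Counting conics in quintic Calabi-Yau hypersurfaces}\label{sec:conics}
\subsection{Combinatorics of conics in the central fiber}
A generic quintic contains exactly $609250$ conics, all smooth \cite{K3}.
Let $f$ be generic, and let $C\subset X_0$ be a conic with $f|_{Z_C}=0$.
By Lemma \ref{lem:nec}, this includes every limit of conics in $X_t$.
The scheme $Z_C$ imposes $\mu=10-2|S|$ independent conditions, because $C$ is a
complete intersection and $H^1(\OO_C(|S|))=0$.
There are three kinds of conics with a given $S$.
\begin{itemize}
\item Smooth conics. These are covered by Theorem \ref{thm:seven}.
\item Double lines. The line and its plane depend on $(6-2|S|)+2<\mu$
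parameters, so these do not occur.
\item Pairs $L_1\cup L_2$. Put $S_k=\{i:L_k\subset H_i\}$. The node and the two
directions depend on
\[
(4-|S|)+(3-|S_1|)+(3-|S_2|)=\mu-|S_1\cap S_2|
\]
parameters, so $S_1\cap S_2=\emptyset$.
\end{itemize}
In the last case, Lemma \ref{lem:dim} shows that $C$ is a reduced solution in the
variety $V$ of pairs with the given $S_1,S_2$.
Write $f|_C=gh$. On the incidence variety $h$ is an arbitrary section of
$\OO_C(|S|)$. So the same lemma shows that $f|_C$ has ten simple zeros, none at
the node.

\begin{thm}\label{thm:conics}
For generic $f$, the limits of the conics in $X_t$ are exactly the following.
\begin{enumerate}
\item[(a)] In each $H_i$, the $67200$ smooth conics of class $(1)$.
Each has one lift.
\item[(b)] For each $i<j$, the $24625$ pairs of lines $L\subset H_i$,
$L'\subset H_j$ which meet each other, avoid the edges, and meet the remaining
three hyperplanes in zeros of $f$. Each has one lift.
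\item[(c)] The $375$ pairs of spokes through a common vertex whose special points
lie on disjoint edges. Each has $72$ lifts.
\end{enumerate}
\end{thm}

\subsection{Proof of the theorem}
\subsubsection{Liftability of pairs of lines}
\begin{lem}\label{lem:pairs}
A pair $C$ as above lifts if and only if $|S_1|=|S_2|$. If this common value is
$\sigma$, the number of lifts is $\sigma\,\big((2\sigma)!/2^\sigma\big)^2$.
\end{lem}
\begin{proof}
Write the conics near $C$ as the images of $\{XY=\epsilon Z^2\}$ under
$x_i=a_iX+b_iZ+c_iY$, with $L_1=\{Y=0\}$ and $L_2=\{X=0\}$.
At $C$ we have $x_i=c_iY\ne0$ for $i\in S_1$, $x_i=a_iX\ne0$ for $i\in S_2$, and
$b_i\ne0$ for $i\notin S$.
Normalize $c_i=1$ for one $i\in S_1$, $a_i=1$ for one $i\in S_2$, and $x_i=Z$ for
one $i\notin S$.
Then $\epsilon$ and the other ten coefficients are local coordinates on the
Hilbert scheme.

Take a lift, and substitute $(X,Z,Y)=(x,1,\epsilon/x)$ in $\prod x_i=-tf$.
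Take leading terms with respect to the parameter of the lift, and compare their
orders at $x=0$.
The order is $0$ for $f$ and for $x_i$, $i\notin S$, and it is $1$ for
$i\in S_2$.
For $i\in S_1$ it is at least $-1$, with equality exactly when $a_i/\epsilon$ and
$b_i/\epsilon$ stay bounded.
Hence $|S_2|\le|S_1|$. By symmetry $|S_1|=|S_2|=\sigma$, and all these quotients
are bounded. We may therefore put
\[
(a_i,b_i)=\epsilon(a_i',b_i')\ \ (i\in S_1),\qquad
(b_i,c_i)=\epsilon(b_i',c_i')\ \ (i\in S_2),\qquad t=\lambda\epsilon^\sigma,
\]
and the new variables have limits along every lift.

In these variables $\prod_{i\in S}x_i=\epsilon^\sigma h'$, with $h'$ regular on
the family of conics. The equation becomes $gh'+\lambda f=0$.
It consists of $11$ equations in $\epsilon$ and $11$ other variables.
For $\epsilon=0$,
\[
h'|_{L_1}=\prod_{i\in S_2}a_i\prod_{i\in S_1}(a_i'X^2+b_i'XZ+c_iZ^2),
\]
and similarly on $L_2$.
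So the solutions over $C$ correspond to the distributions of the $2\sigma$ zeros
of $h$ on each line among $\sigma$ quadratic factors. The value at the node
determines $\lambda\ne0$.
These solutions are reduced, since $C$ is a reduced solution in $V$ and the zeros
of $h$ are simple.
Each extends to one smooth branch with parameter $\epsilon$, and this branch gives
$\sigma$ conics for each small $t\ne0$.
\end{proof}

Since $|S|\le4$, we have $\sigma=1$ or $2$.
If $\sigma=2$, the node is a vertex and the lines are spokes.
This gives the $5\cdot3\cdot5^2=375$ pairs in (c), with $2\cdot6^2=72$ lifts each.
If $\sigma=1$ we obtain the pairs in (b), which we now count.

\subsubsection{Pairs of lines meeting on a face}
Take $S_1=\{0\}$, $S_2=\{1\}$ and $P=H_0\cap H_1=\st{234}$.
Let $\mathcal Y$ be the scheme of lines in $H_0$, not contained in $H_2$, $H_3$ or
$H_4$, on which $x_2x_3x_4$ divides $f$. It is a smooth curve by Bertini's theorem.
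By (G1) none of its members lies in $H_1$.
Divisibility passes to limits. So the further lines in its closure are chords
lying in $H_0\cap H_j$, $j=2,3,4$, with feet on the boundary triangle $\partial P$.
Let $\Gamma\subset P$ be the image cycle of this closure under
$L\mapsto L\cap H_1$.
Define $\mathcal Y'$ and $\Gamma'$ by exchanging the indices $0$ and $1$.

\begin{lem}
The curve $\Gamma$ has degree $175$. At each special point of $\partial P$ it has
$20$ smooth branches, none of them tangent to a branch of $\Gamma'$.
The two curves have no other common point on $\partial P$.
\end{lem}
\begin{proof}
We intersect $\Gamma$ with the edge $\st{34}$. Let $o$ be a special point on it.
Projection from $o$ identifies the planes $H_0\cap H_3$ and $H_0\cap H_4$.
The two quintic curves cut out by $f$ then meet at the five special points of
$\st{12}$, and by (G1) nowhere else on $x_1x_2=0$.
Adding $x_1x_2x_4Q$ to $f$ moves only one of the curves, and moves its tangents at
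these five points. So all $25$ intersections are transverse for generic $f$.
The lines from $o$ to the five special points are then not tangent to $\{f=0\}$,
and do not belong to $\mathcal Y$. The other $20$ lines do.

Near each of these, the lines meeting both quintic curves are parametrized by
their point $y\in P$, and $\mathcal Y$ is given by $f(L\cap H_2)=0$.
On the edge this equation is $f(y)=0$, so we get a smooth branch transverse to
the edge.
Its slope is a nonconstant affine function of $\partial f/\partial x_1(o)$, because
$x_1/x_2$ is finite and nonzero on the line through $o$.
Adding a multiple of $x_1x_3^2x_4^2$ to $f$ changes this derivative, but leaves
the two quintic curves and $\Gamma'$ fixed. Hence $\Gamma$ and $\Gamma'$ have no
common tangent at $o$.

Next take one of the $25$ chords in $\st{134}$ with foot on $\st{34}$.
A nearby line is given by its projection to $\st{134}$ and an equation
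$x_2=\epsilon\ell$, with $\ell$ a normalized linear form on the projection.
At $\epsilon=0$ the condition is that $\ell x_3x_4$ divides $f$.
By (G2) it has three reduced solutions. These give three branches with parameter
$\epsilon$, transverse to the edge since $\ell$ is nonzero at the foot.
Thus $\deg\Gamma=5\cdot20+25\cdot3=175$.
The corresponding chords for $\Gamma'$ lie in $\st{034}$, so their feet are
different by (G1).
\end{proof}

In particular, $\Gamma$ and $\Gamma'$ have no common component.
Away from $\partial P$, the scheme $\mathcal Y\times_P\mathcal Y'$ is the reduced
scheme of solutions in $V$. By B\'ezout's theorem it has
\[
175^2-15\cdot20^2=24625
\]
points. This proves (b).
By symmetry, all $H_i$ contain the same number of conics of class (1).
By Theorem \ref{thm:seven} and Katz's count, this number is
\[
\tfrac15\,(609250-10\cdot24625-375\cdot72)=67200 .
\]
The proof of Theorem \ref{thm:conics} is complete.\qed

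\section{Counting rational curves of large degree}\label{sec:large}
\begin{thm}\label{thm:large}
There is an integer $d_0$ such that the following holds for all $d\ge d_0$.
\begin{enumerate}
\item For generic $f$, each $H_i$ contains at least $420^d$ rational curves of
degree $d$ and class $(1)$ which have exactly one lift. These lifts are rigid.
\item For every good $f$, some cycle of degree $d$ composed of edges, chords and
spokes has at least $549^d$ rigid lifts.
\end{enumerate}
Consequently $549^d\le r_d\le5^{5d+1}$.
\end{thm}

\subsection{Combinatorics of chains in the central fiber}
Fix a large multiple $w$ of $3$ and put $T=10w/3$. Let
\[
(w_0,\dots,w_N)=(1,1,1,2,3,\dots,w-1,w,\dots,w,w-1,\dots,3,2,1,1,1),
\]
where $w$ is repeated many times, and put $w_{-1}=w_{N+1}=0$.
We call $k=0,\dots,N$ the \emph{levels}. The \emph{plateau} is the set of $k$ with
$w_{k-2}=\dots=w_{k+2}=w$.

Take indices $i_{-1},\dots,i_{N+2}\in\{0,\dots,4\}$ beginning with $3,4,1,2$, any
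four consecutive ones being distinct. At level $k$ we write
\[
(A,l,m,A')=(i_{k-1},i_k,i_{k+1},i_{k+2}),
\]
and let $B$ be the fifth index.
The step from $k$ to $k+1$ is \emph{square} if $i_{k+3}=A$, and \emph{pentagonal}
if $i_{k+3}=B$. We use two sequences.
\begin{itemize}
\item In the \emph{square case}, all steps are square and $I=\{1,2,3,4\}$.
Then $B=0$ at every level.
\item In the \emph{pentagonal case}, the steps between two plateau levels are
pentagonal, the others are square, and $I=\{0,1,2,3,4\}$.
\end{itemize}

Define $D(k)\in\mathbb Z^5$ by
\[
D_l=D_m=0,\quad D_A=w_{k-1},\quad D_{A'}=w_{k+1},\quad D_B=T-w_{k-1}-w_{k+1}.
\]
These will be the orders of smallness of the coordinates on the part of the curve
at level $k$.
Put $D_i(-1)=D_i(0)+\delta_{i1}$, $D_i(N+1)=D_i(N)+\delta_{i,i_N}$, and
\[
\nu_i(k)=w_k-D_i(k-1)+2D_i(k)-D_i(k+1).
\]

\begin{lem}\label{lem:nu}
All $\nu_i(k)$ are nonnegative, and $\nu_l=\nu_m=0$.
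For $0<k<N$ their sum is $5w_k$.
The triple $(\nu_A,\nu_B,\nu_{A'})$ is $(0,2,2)$ at level $0$ and $(2,2,0)$ at
level $N$. In the interior of the plateau it is $(2w,w,2w)$ in the square case and
$(\frac{5w}3,\frac{5w}3,\frac{5w}3)$ in the pentagonal case.
\end{lem}
\begin{proof}
The equalities follow by substitution.
On the plateau, each of $\nu_A,\nu_{A'}$ is $2w$ or $5w/3$.
Between two square steps,
\[
\nu_A=w_k+2w_{k-1}-w_{k+2},\qquad \nu_{A'}=w_k+2w_{k+1}-w_{k-2}.
\]
Since consecutive $w_k$ differ by at most $1$, this gives
$\nu_A,\nu_{A'}\ge2w_k-4$ and $\nu_B\ge w_k-4$.
For $k=1,2,3,4$ the triples are $(1,1,3)$, $(0,1,4)$, $(0,3,7)$, $(2,3,10)$.
The other end is symmetric.
\end{proof}

\begin{defn}
A \emph{bud} at level $k$ is a chord in a face $\st{jlm}$, $j\in I$, with foot on
$\st{lm}$, together with an index for each of the five zeros of $f$ on it.
The special point where $x_l=0$ has index $l$, and the other one has index $m$.
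The remaining three zeros have indices outside $\{j,l,m\}$, and each element of
$I\setminus\{j,l,m\}$ must occur.
A \emph{single zero} at level $k$, $0<k<N$, is a special point of $\st{lm}$ with an
index in $\{A,B,A'\}$.

A \emph{pattern} consists of an initial special point on $\st{34}$, a final special
point on $\st{i_{N+1}i_{N+2}}$, and, for each $0<k<N$, a list of single zeros and
a list of $b_k$ buds. Repetitions are allowed. We require that at level $k$:
\begin{itemize}
\item each special point of $\st{lm}$ occurs exactly $w_k$ times, and each chord at
most $w_k$ times;
\item each index $i$ is carried by exactly $\nu_i(k)+b_k$ zeros in total;
\item $b_k=0$ if $k$ is not on the plateau.
\end{itemize}
At the levels $k=0,N$ we put $b_k=0$ and take $\nu_i(k)$ single zeros of index $i$,
with no special point attached.
\end{defn}

By Lemma \ref{lem:nu}, any level can be filled without buds.
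The \emph{cycle} of a pattern is the sum of the edges $w_k\st{i_ki_{k+1}}$ for
$0<k<N$, the chords of its buds, and two spokes. These join the initial point to
$\st1$ and the final point to $\st{i_N}$. The degree of the cycle is
$d=\sum_{k=0}^N(w_k+b_k)$.

At level $k$, give $w_k$ numbered slots to each special point and to each chord.
Let $\mu_k$ be the number of ways to place the entries of the lists in distinct
slots belonging to them, equal entries being indistinguishable.
This is a product of multinomial coefficients. Put
$\Lambda=\mu_1\cdots\mu_{N-1}$.

\subsection{Proof of the theorem}
\subsubsection{The leading equations}
Fix a good $f$ and a pattern. For $i\in I$ put
\[
p_i(s)=c_i\,\tau^{D_i(0)}s^{\delta_{i1}}\prod_a(1-s/a),\qquad c_1=c_2=c_4=1,
\]
where $a$ runs over the zeros of index $i$. Zeros of index $0$ are ignored if
$0\notin I$. The position of a zero at level $k$ is
\[
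a=\tau^{-k}z_a\ \ \text{(single zero)},\qquad
a=\tau^{-k}z_a(1+\tau^{D_j(k)}y_a)\ \ \text{(zero of a bud)}.
\]
The zeros of one bud share one variable $z_a\in\CC^*$, and $y_a=0$ for its zero of
index $l$. Apart from this, the $z_a$ at one level are required to be distinct.

By the definition of $\nu$, the number of zeros of $p_i$ below level $k$,
including $s=0$, is
\begin{equation}\label{eq:slope}
\sum_{k'<k}(w_{k'}+b_{k'})-D_i(k)+D_i(k-1).
\end{equation}
So the $p_i$ are binary forms of degree $d$, and $p_{i_N}$ has a simple zero at
$s=\infty$.
For small $\tau\ne0$, our variables are local coordinates on the slice
\[
\Sigma=\{p:\ p_1(0)=0,\ p_1'(0)=p_4(0)=1,\ p_{i_N}(\infty)=0\}
\]
to the action of $GL_2$.
They are recovered from $p$ through $\tau=p_2(0)$, the values $p_i(0)$ and the
zeros. A curve has at most $d^2$ birational parametrizations in $\Sigma$.

By \eqref{eq:slope}, the point $p(\tau^{-k}z)$ has homogeneous coordinates
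$\tau^{D_i(k)}(P_{i,k}(z)+O(\tau))$, where
\begin{equation}\label{eq:P}
P_{i,k}(z)=c_iz^{\delta_{i1}}\prod_{a\text{ below }k}(-z/z_a)
\prod_{a\text{ at }k}(1-z/z_a)
\end{equation}
and $a$ has index $i$.
The factors of $P_{l,k}$ and $P_{m,k}$ at level $k$ come from buds, and they agree.
Thus
\[
u_k(z):=P_{m,k}(z)/P_{l,k}(z)=\gamma_kz^{w_k},
\]
where $\gamma_k$ is, up to sign, a Laurent monomial in the $c_i$ and the $z_a$
below level $k$.
At level $N$, the ratio $R=P_{A',N}/P_{m,N}$ is such a monomial too, and is
independent of $z$.

After dividing each $p(a)$ by a power of $\tau$, the equations \eqref{eq:star} are
holomorphic at $\tau=0$. There they read as follows.
\begin{itemize}
\item At $s=0$: the point $(x_3,x_4)=(c_3,1)$ is special. We take the initial
point of the pattern.
\item At level $0$: $f(0,z_a,0,c_3,1)=0$. By (G2) this has four simple nonzero
solutions. We fix an assignment of them to the four zeros.
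\item At a single zero of level $0<k<N$: $u_k(z_a)$ equals the value of $x_m/x_l$
at its special point.
\item At a bud with variable $z_a$: let $L,M,J\neq0$ be the values at $z_a$ of
$P_{l,k},P_{m,k},P_{j,k}$ with the factors of this bud removed.
Then $M/L=u_k(z_a)$. Let $\eta$ be the $y$-variable of the zero of index $m$.
For $z=z_a(1+\tau^{D_j(k)}y)$, the curve tends to the line
\[
(x_l,x_m,x_j)=(-Ly,\ M(\eta-y),\ J).
\]
The other coordinates in $I$ are of higher order, because each has a zero in the
bud and has $D_i(k)>0$.
The equations at $y=0$ and $y=\eta$ say that this line is the given chord.
Equivalently, $u_k(z_a)$ is the value of $x_m/x_l$ at the foot, and $M\eta/J$ has a
prescribed nonzero value.
The other $y$-variables are then prescribed simple zeros of $f$ on the chord.
\item At $s=\infty$: the point $(x_m,x_{A'})=(1,R)$ is special. We ask it to be the
final point of the pattern, and call this the \emph{closing equation}.
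\item At level $N$: $f$ vanishes at $(x_l,x_m,x_{A'})=(1/u_N(z_a),1,R)$.
If the closing equation holds, this line is a spoke, and there are four simple
solutions $z_a\in\CC^*$.
\end{itemize}

Call a solution at $\tau=0$ of the equations below level $N$ a
\emph{partial solution}.
Each equation $u_k(z)=\text{const}$ has $w_k$ simple roots, which play the role of
the slots. By (G1), different special points and chords give different roots.
Solving level by level, first for the $z_a$ and then for the $y_a$, we obtain the
following.

\begin{lem}\label{lem:partial}
There are $\Lambda$ partial solutions, for each $c_0\in\CC^*$ if $0\in I$.
At a solution of all the equations at $\tau=0$, the equations other than the
closing one have invertible Jacobian in the variables other than $\tau$ and $c_0$.
\qed
\end{lem}

\subsubsection{Liftability in the pentagonal case}
\begin{prop}\label{prop:pent}
In the pentagonal case, the cycle of the pattern has at least
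$3^{-N}d^{-2}\Lambda$ rigid lifts.
\end{prop}
\begin{proof}
The partial solutions form an unramified cover of degree $\Lambda$ of the line
$c_0\in\CC^*$. We first compute $\kappa=d\log R/d\log c_0$.
Choose $\zeta_k$ so that $u_k(\zeta_k)$ is a general constant, and put
\[
E_i(k)=\frac{d\log (P_{i,k}/P_{l,k})(\zeta_k)}{d\log c_0}.
\]
Then $E_i(0)=\delta_{i0}$, $E_l(k)=E_m(k)=0$ and $\kappa=E_{A'}(N)$.
The ratios $\zeta_k/z_a$ at level $k$ are constant.
So \eqref{eq:slope} and \eqref{eq:P} show that $E(k+1)-E(k)$ is a multiple of
$D(k+1)-D(k)$. The multiple is determined by $E_{i_{k+2}}(k+1)=0$:
\[
E(k+1)=E(k)+\frac{E_{A'}(k)}{w_{k+1}}\big(D(k+1)-D(k)\big).
\]
In particular $\sum_iE_i(k)=1$.
For $(e_k,e_k')=(E_A(k),E_{A'}(k))$ this gives
\[
(e_{k+1},e'_{k+1})=
\begin{cases}
\big(\frac{w_k}{w_{k+1}}e_k',\ e_k+\frac{w_{k+2}-w_{k-1}}{w_{k+1}}e_k'\big)
 &\text{(square step)},\\[2pt]
\big(e_k',\ 1-e_k-\frac43e_k'\big)&\text{(pentagonal step)}.
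\end{cases}
\]
The pair is $(0,0)$ until the plateau begins.
The pentagonal steps then give $e'=1,-\frac13,\frac49,\frac{20}{27},\dots$.
By induction the $h$-th of these numbers has exact denominator $3^{h-1}$.
So $|e_k-e'_k|\ge3^{-N}$ at the end of the plateau.
A square step only changes the sign of $w_k(w_{k+1}e_k-w_{k-1}e_k')$, and for $k=N$
this quantity is $-\kappa$. Hence $\kappa$ is a constant with $|\kappa|\ge3^{-N}$.

On a component $c_0=\xi^h$ of the cover, $R$ is a constant multiple of
$\xi^{\kappa h}$. So the closing equation has $|\kappa|\Lambda$ solutions in all,
and they are simple.
Complete each of them at level $N$.
By Lemma \ref{lem:partial}, each extends to a family of regular solutions of
\eqref{eq:star} with parameter $\tau$.
Evaluating $t=-\prod p_i/f(p)$ at a general point of level $0$ shows that $t$ is a
unit times $\tau^T$. So $dt\ne0$ for small $\tau\neq0$, and Lemma \ref{lem:lift}
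gives rigid curves.
For each small $t\neq0$ we get at least $3^{-N}\Lambda$ distinct points of $\Sigma$.
The limit of each family contains the cycle of the pattern, and equals it because
the degrees agree.
\end{proof}

\subsubsection{Curves of class $(1)$}
In the square case there is no variable $c_0$, and we close the chain by moving $f$.
We normalize $f$ as in Lemma \ref{lem:good}.

\begin{lem}\label{lem:recip}
In the square case, the closing equation has the form $\chi=\pm1$.
The character $\chi$ of $\TT$ and the sign depend only on the pattern.
Suppose a plateau level has single zeros of indices $A$ and $0$ at special points
with parameters $r$ and $r'$. Exchanging their indices multiplies $\chi$ by
$(r/r')^{\pm w}$.
\end{lem}
\begin{proof}
For $1\le k\le N$ let $X_i$ be the lowest coefficient of $P_{i,k}$, which is also
the highest coefficient of $P_{i,k-1}$. Put
\[
J_k=(X_A/X_l)^{w_kw_{k+1}}(X_m/X_l)^{w_{k-2}w_{k-1}}(X_{A'}/X_l)^{-w_{k-1}w_k}.
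\]
Then $J_1=1/c_3$ and $J_N=1/R$.
Weil reciprocity \cite[Chapter III]{S} says that for nonzero rational functions
$u,v$ on $\PP^1$, the values of $v^{\operatorname{ord}u}/u^{\operatorname{ord}v}$ at
all points have product $\pm1$, with a sign determined by the orders.
For $0<k<N$ apply it to
\[
u=u_k,\qquad v=(P_{A,k}/P_{l,k})^{w_{k+1}}(P_{A',k}/P_{l,k})^{-w_{k-1}}.
\]
By \eqref{eq:slope}, $v$ behaves like $z^{-w_{k-2}w_{k-1}}$ at $0$, and like
$z^{w_k(w_{k+1}-w_{k-1})-w_{k+1}w_{k+2}}$ at $\infty$.
So the factors at $0$ and $\infty$ are $J_k$ and $J_{k+1}$, and
\[
J_kJ_{k+1}=\pm\prod_{z\in\CC^*}u_k(z)^{\operatorname{ord}_zv}.
\]
Each $u_k(z)$ which occurs is the coordinate of a special point or a foot
prescribed by the pattern. So it is a character of $\TT$ up to sign.
Finally, a single zero of index $A$ has $\operatorname{ord}v=w_{k+1}$, and one of
index $0$ has $\operatorname{ord}v=0$.
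\end{proof}

Let $\mathcal F$ be the set of characters of $\TT$ which omit some value in $\CC^*$
on $\TT^\circ$. This set is finite.
Indeed, a fiber of the $h$-th power of a primitive character consists of $h$
translates of the kernel of that character. If the fiber misses $\TT^\circ$, these
are among the finitely many components of $\TT\setminus\TT^\circ$.

\begin{prop}\label{prop:square}
In the square case, suppose that $\chi\notin\mathcal F$.
Then for generic $f$, at least $d^{-2}\Lambda$ curves of degree $d$ in $H_0$ are
given by regular solutions of \eqref{eq:star}.
\end{prop}
\begin{proof}
Choose a good $f_0$ for which the closing equation holds.
By Lemma \ref{lem:recip}, it holds for all $\Lambda$ partial solutions at once.
Fix one of them. It is completed by choosing two of the four solutions at level
$N$, say $z$ and $z'$, as the zeros of index $A$.
By Lemma \ref{lem:partial}, we can solve all equations but the closing one in terms
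of $(f,\tau)$ near $(f_0,0)$. The closing equation becomes $\Theta(f,\tau)=0$, with
$\Theta(f_0,0)=0$.

We claim that
\begin{equation}\label{eq:first}
\frac{\partial\Theta}{\partial\tau}(f_0,0)
=\alpha_0+\alpha_1\Big(\frac1z+\frac1{z'}\Big)+\frac{\alpha_2}{zz'},
\qquad\alpha_2\ne0,
\end{equation}
with $\alpha_0,\alpha_1,\alpha_2$ independent of the choice of $z,z'$.
Indeed, these two variables enter the equations at a level $k<N$ only through a
factor $1-\tau^{N-k}z_a(1/z+1/z')+O(\tau^2)$.
So the first $\tau$-derivatives of the lower variables are affine in $1/z+1/z'$.
The point $p(\infty)$ is
\[
(x_l,x_m,x_{A'},x_A)=\Big(0,\ 1,\ R,\ \frac{\tau R'}{zz'}\Big)+O(\tau^2),
\]
where $R$ and $R'$ are monomials in the lower variables.
Moreover $\partial f_0/\partial x_A\ne0$ at the final point, by (G2) for the spoke
to $\st A$. This proves \eqref{eq:first}.

If \eqref{eq:first} vanished for all six pairs, then $\alpha_1+\alpha_2/z=0$ would
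hold for four different values of $z$. This is impossible, so we can choose a pair
for which it is nonzero.
The whole system then has invertible Jacobian. It has a solution for each $f$ near
$f_0$, with $\tau\ne0$ as soon as $\Theta(f,0)\ne0$.
The character $\chi$ is not constant. So there are forms $f$ arbitrarily near $f_0$
with $\Theta(f,0)\ne0$ for all partial solutions.
For such $f$ we obtain $\Lambda$ distinct regular solutions in $\Sigma$.
They persist on an open set of forms, which contains generic ones.
\end{proof}

\subsubsection{The count}
Let $\beta$ be a large multiple of $15$. We fill all levels in the interior of the
plateau in the same way, and the other levels arbitrarily without buds.

In the pentagonal case take $w=555\beta$.
There are $75$ chords, each carrying $6$ buds, and we use every bud $\beta$ times.
We use each special point $w/3$ times with each of the indices $A,B,A'$.
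By symmetry and Lemma \ref{lem:nu}, the conditions on a pattern hold.
The level has degree $w+450\beta=1005\beta$. By Stirling's formula,
\[
\begin{aligned}
\lim_{\beta\to\infty}\frac{\log\mu_k}\beta
&=555\log243+75\,(555\log555-549\log549)\\
&=1005\log549+555\Big(75\log\frac{555}{549}-\log\frac{549}{243}\Big).
\end{aligned}
\]
The last bracket is $0.8152\ldots-0.8150\ldots>0$.
So $\mu_k>549^{1005\beta}$ for large $\beta$.

In the square case take $w=853\beta$.
There are $50$ chords. Each carries $3$, $3$ and $1$ buds with two, one and no
zeros of index $0$, respectively. We use each of these buds $\beta$, $2\beta$ and
$4\beta$ times, respectively.
Then $b_k=650\beta$, and the buds supply $(675\beta,600\beta,675\beta)$ zeros of the
indices $(A,0,A')$.
So we need $(1681\beta,903\beta,1681\beta)$ single zeros, and we divide them equally
among the five special points.
The level has degree $1503\beta$, and $\beta^{-1}\log\mu_k$ tends to
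\begin{multline*}
903\log\frac{4265}{903}+3362\log\frac{4265}{1681}\\
+50\,(853\log853-840\log840-14\log2)=9078.59\ldots
\end{multline*}
This exceeds $1503\log420=9078.50\ldots$, so $\mu_k>420^{1503\beta}$ for large
$\beta$.

Fix such a $\beta$, so large that no quotient of two elements of $\mathcal F$ is
$(r/r')^{\pm w}$ for distinct special points of one edge.
Let the length of the plateau grow. The degrees obtained form an arithmetic
progression.
To raise the degree by one, add at some level a bud whose three zeros are split as
$2+1$. Then move one single zero from the index which received two to the index $j$.
A bounded number of such changes reaches every large $d$.
In the square case, at most one further exchange as in Lemma \ref{lem:recip} gives
$\chi\notin\mathcal F$.
These changes alter $\Lambda$ by a factor bounded independently of $d$.
Proposition \ref{prop:square} and Lemma \ref{lem:lift} now prove (1).

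In the pentagonal case the ratio $\mu_k/549^{1005\beta}$ tends to infinity with
$\beta$, so we may also assume that it exceeds $4$.
This absorbs the factor $3^{-N}d^{-2}$ in Proposition \ref{prop:pent}, and (2)
follows. The bounds for $r_d$ follow from Lemma \ref{lem:rigid}.\qed

\section{Hypersurfaces of higher dimension}\label{sec:higher}
Let $X\subset\PP^{n-1}$ be a generic hypersurface of degree $n\ge5$, and let $W$ be
a generic linear subspace of codimension $n-4$.
The space of pointed maps $(\PP^1,0)\to(X,X\cap W)$ of degree $d$, up to
reparametrization, has expected dimension zero.
Let $r_d(n)$ be the number of its reduced isolated points.
These are not multiple covers, since a cover can be deformed.

\begin{thm}
For each $n\ge5$ and all sufficiently large $d$,
\[
(n^n/13)^d\le r_d(n)\le n^{nd+1}.
\]
\end{thm}
\begin{proof}
The maps are defined by $nd+1$ equations of degree $n$ and by linear equations.
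So the upper bound follows as in Lemma \ref{lem:rigid}.
Reduced isolated solutions persist under deformation, since the expected dimension
is zero. It is therefore enough to prove the lower bound for one pair $(X,W)$.

Take $X_t=\{x_0\cdots x_{n-1}+tf=0\}$ with $f$ generic.
Then $f$ is nonzero at the vertices and has $n$ distinct zeros on each edge and
each spoke.
Use the pentagonal case without buds, and put $D_i(k)=1$ for all $i\ge5$ and all $k$.
Then $\nu_i(k)=w_k$ for these $i$. So there are $nw_k$ zeros at an inner level, and
$n-1$ at each end level, as required.
The new variables $c_5,\dots,c_{n-1}$ do not appear in the equations at $\tau=0$,
and the computation of $\kappa$ is unchanged.
Thus the proof of Proposition \ref{prop:pent} gives at least $3^{-N}\Lambda$ families
of regular solutions in $\Sigma$.
Their parameters are a small $\tau$ and a point $c=(c_5,\dots,c_{n-1})$ of any fixed
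compact subset of $(\CC^*)^{n-5}$. On each family,
\[
p_i(0)=c_i\tau\ \ (i\ge5),\qquad t=U(\tau,c)\,\tau^T\prod_{i\ge5}p_i(0),
\]
where $U(0,c)$ is a nonzero constant.
So $t,p_5(0),\dots,p_{n-1}(0)$ are local coordinates for small $\tau\ne0$.

For small $\delta\neq0$, take $t=\delta^{T+n-5}$ and
$W=\{x_1=0,\ x_i=\delta x_4\ (i\ge5)\}$.
With $\tau=\delta\theta$ and $c_i=1/\theta$, the remaining condition is
$U\theta^T=1$, which has a solution on every family.
These solutions are reduced and isolated, so $r_d(n)\ge3^{-N}d^{-2}\Lambda$.

Let $w$ be a multiple of $3n$. In the interior of the plateau, divide the zeros of
each index equally among the $n$ special points.
Then $\mu_k^{1/w}$ tends to $(3/5)^5n^n>n^n/13$ as $w\to\infty$.
So we may fix $w$ with $\mu_k>4\,(n^n/13)^w$.
To reach every large $d$, insert fewer than $w$ further terms $1$ at the beginning
of $(w_k)$.
The only new triples $(\nu_A,\nu_B,\nu_{A'})$ are $(2,0,3)$, $(2,1,2)$ and
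$(1,2,2)$, so the construction still applies. This gives the lower bound.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BF}{\sc Ballico, E. and Fontanari, C.,}
{\it Finiteness of rational curves of degree 12 on a general quintic threefold.}
arXiv:1607.07994.
\bibitem{CDGP}{\sc Candelas, P., de la Ossa, X., Green, P. and Parkes, L.,}
{\it A pair of Calabi-Yau manifolds as an exactly soluble superconformal theory.}
Nuclear Phys. B 359 (1991), 21--74.
\bibitem{C}{\sc Clemens, H.,}
{\it Homological equivalence, modulo algebraic equivalence, is not finitely
generated.} Publ. Math. IHES 58 (1983), 19--38.
\bibitem{Co}{\sc Cotterill, E.,}
{\it Rational curves of degree 10 on a general quintic threefold},
arXiv:math/0412002;
{\it Rational curves of degree 11 on a general quintic threefold},
arXiv:0711.2758.
\bibitem{CSV}{\sc Couso-Santamar\'ia, R., Schiappa, R. and Vaz, R.,}
{\it On asymptotics and resurgent structures of enumerative Gromov-Witten
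invariants.} arXiv:1605.07473.
\bibitem{F}{\sc Fulton, W.,} {\it Intersection theory.} Second edition, Springer, 1998.
\bibitem{G}{\sc Gross, M.,}
{\it Mirror symmetry for $\PP^2$ and tropical geometry.}
Adv. Math. 224 (2010), 169--245.
\bibitem{GS}{\sc Gross, M. and Siebert, B.,}
{\it From real affine geometry to complex geometry.}
Ann. of Math. (2) 174 (2011), 1301--1428.
\bibitem{GLP}{\sc Gruson, L., Lazarsfeld, R. and Peskine, C.,}
{\it On a theorem of Castelnuovo, and the equations defining space curves.}
Invent. Math. 72 (1983), 491--506.
\bibitem{JK}{\sc Johnsen, T. and Kleiman, S.,}
{\it Rational curves of degree at most 9 on a general quintic threefold.}
arXiv:alg-geom/9510015.
\bibitem{K1}{\sc Katz, S.,}
{\it Degenerations of quintic threefolds and their lines.}
Duke Math. J. 50 (1983), 1127--1135.
\bibitem{K2}{\sc Katz, S.,}
{\it Lines on complete intersection threefolds with $K=0$.}
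Math. Z. 191 (1986), 293--296.
\bibitem{K3}{\sc Katz, S.,}
{\it On the finiteness of rational curves on quintic threefolds.}
Compositio Math. 60 (1986), 151--162.
\bibitem{K4}{\sc Katz, S.,}
{\it Rational curves on Calabi-Yau threefolds.} arXiv:alg-geom/9202001.
\bibitem{MR}{\sc Mak, C. Y. and Ruddat, H.,}
{\it Tropically constructed Lagrangians in mirror quintic threefolds.}
arXiv:1904.11780.
\bibitem{M}{\sc Mikhalkin, G.,}
{\it Enumerative tropical algebraic geometry in $\mathbb R^2$.}
J. Amer. Math. Soc. 18 (2005), 313--377.
\bibitem{N}{\sc Nishinou, T.,}
{\it Counting curves via degeneration.} arXiv:1108.2802.
\bibitem{NS}{\sc Nishinou, T. and Siebert, B.,}
{\it Toric degenerations of toric varieties and tropical curves.}
Duke Math. J. 135 (2006), 1--51.
\bibitem{R}{\sc Ran, Z.,}
{\it Regular and rigid curves on some Calabi-Yau and general-type complete
intersections.} arXiv:2207.01096.
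\bibitem{S}{\sc Serre, J.-P.,} {\it Algebraic groups and class fields.}
Graduate Texts in Math. 117, Springer, 1988.
\bibitem{W}{\sc Wu, X.,}
{\it Residual intersections and some applications.} arXiv:alg-geom/9403001.
\end{thebibliography}
\end{document}
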